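\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\pd}{\partial}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fL}{\mathfrak{L}}
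\newcommand{\Ei}{\mathsf{E}}
\newcommand{\tr}{\operatorname{tr}}

\title[Global mirror symmetry in central charge one]{Global mirror symmetry in central charge one:\\ a genus-one criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach a discriminant to every cohomological field theory of central charge one. It is a polynomial in three genus-one correlators. We prove that the theory is generically semisimple if and only if the discriminant is non-zero. In that case the rank is $6$, $8$, $9$ or $10$, the rank and the three correlators determine the theory in all genera, and for rank different from $6$ the theory is the Saito--Givental theory of a simple elliptic singularity. As an application we find the FJRW and Gromov--Witten limit points of an arbitrary one-parameter family of simple elliptic singularities.
\end{abstract}

\maketitle
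\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Since the computation of Candelas, de la Ossa, Green and Parkes \cite{CDGP}, a mirror theorem has meant that an enumerative theory agrees with the expansion of a B-model at a distinguished point of its moduli space. Chiodo and Ruan \cite{CR} proposed to treat all such points together. Some of them should produce Gromov--Witten (GW) theories, and others the Fan--Jarvis--Ruan--Witten (FJRW) theories of \cite{FJR}.

Simple elliptic singularities were the first examples for which this could be tested in all genera. The proofs take one A-model at a time. Its ring and several genus-0 correlators are computed and matched with the B-model, and the rest is reconstructed. Semisimplicity of the A-model is known only at the end. Here we prove a mirror theorem that applies to every cohomological field theory (CohFT) with the appropriate grading. Neither its ring nor its semisimplicity has to be known. The only condition is that one number does not vanish, and this condition is also necessary.

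\subsection{Special limits for simple elliptic singularities}
A simple elliptic singularity is a weighted homogeneous polynomial $W$ with an isolated critical point and weights $(\frac13,\frac13,\frac13)$, $(\frac14,\frac14,\frac12)$ or $(\frac16,\frac13,\frac12)$. It is classified by its Milnor number $\mu=8,9,10$ and by the $j$-invariant of the elliptic curve $C_W=\{W=0\}$. A class $A\in H_1(C_W,\CC)$ with non-zero period $\pi_A$ gives a primitive form $d^3\mathbf{x}/\pi_A$, hence a Frobenius manifold \cite{Sa1}. Givental's formula \cite{Gi} defines a CohFT at its semisimple points. This CohFT extends to the point $W$ (see \cite{MRS}, or Section \ref{sec:models}), and we write $\La^{\rm SG}(W,A)$ for its value there.

Krawitz--Shen \cite{KS} and Milanov--Ruan \cite{MR} identified an FJRW limit and a GW limit in three families. Satake--Takahashi \cite{ST} treated $\PP^1_{3,3,3}$ and $\PP^1_{2,2,2,2}$ in genus $0$ and $1$. The closest work to ours is that of Milanov--Shen \cite{MS}, who considered the families $W+\si\phi$ with $W$ invertible and $\phi$ a marginal monomial. They conjectured that $\si=0$, $\si=\infty$ and the singular values of $\si$ all have FJRW or GW mirrors, classified by the pairs $(\mu,j)$ with $j=0,1728,\infty$. They proved this at $\si=0$, and at all special points when $W$ is a Fermat polynomial. Later He--Li--Shen--Webb \cite{HLSW} proved mirror symmetry at $\si=0$ in any number of variables, apart from chains with a variable of weight $\frac12$. Shen--Zhou \cite{SZ} and Basalaev--Priddis \cite{BP} related particular FJRW and GW theories through quasi-modular forms.

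\subsection{Theories of central charge one}
We use the CohFT axioms as stated in \cite[Section 3.1]{MS}.

\begin{definition}\label{def}
A \emph{CohFT of central charge one} is a CohFT $\La$ with flat unit $\one$ and pairing $\eta$, on a purely even space $H$ of dimension $\mu\geq3$, together with a grading $H=\bigoplus_{d\in\mathbb{Q}\cap[0,1]}H^d$ such that $H^0=\CC\one$ and
$\La_{g,n}(v_1,\dots,v_n)$ has complex degree $g-1+\sum\deg v_i$.
Isomorphisms preserve $\one$, $\eta$ and the grading. \emph{Rescaling} by $\kappa\in\CC^*$ replaces $(\eta,\La_{g,n})$ with $(\kappa\eta,\kappa^{1-g}\La_{g,n})$.
\end{definition}

Let $P\in H^1$ be the vector with $\eta(\one,P)=1$. Put $\nu=1-\mu/12$ and
\begin{equation}\label{ek}
\begin{gathered}
G(s)=\sum_{n\geq1}\langle P,\dots,P\rangle_{1,n}\frac{s^n}{n!},\\
e_2=-24\,G',\qquad e_4=e_2^2-12\nu\,e_2',\qquad e_6=e_2e_4-3\nu\,e_4'.
\end{gathered}
\end{equation}
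The \emph{discriminant} of $\La$ is the number $\Delta=e_4(0)^3-e_6(0)^2$. It depends only on $\mu$ and on the correlators in \eqref{ek} with $n\leq3$. When $\Delta\neq0$ we put $j(\La)=1728\,e_4(0)^3/\Delta$. Our main result is the following.

\begin{theorem}\label{t1}
Let $\La$ be a CohFT of central charge one.
\begin{itemize}
\item[a)] $\La$ is generically semisimple if and only if $\Delta\neq0$. If $\Delta=0$, then there are constants $b,c$ such that
$$G(s)=\frac{bs}{1+cs}+\frac{\nu}{2}\log(1+cs).$$
\item[b)] $\La$ is isomorphic to some $\La^{\rm SG}(W,A)$ if and only if $\Delta\neq0$ and $\mu\neq6$. In this case $W$ is the simple elliptic singularity with invariants $(\mu,j(\La))$.
\item[c)] The map $\La\mapsto(\mu;e_2(0),e_4(0),e_6(0))$ is a bijection from the set of isomorphism classes with $\Delta\neq0$ onto
$$\{6,8,9,10\}\times\{(y_2,y_4,y_6)\in\CC^3\ |\ y_4^3\neq y_6^2\}.$$
\end{itemize}
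\end{theorem}

The theories with $\Delta\neq0$ and $\mu=6$ are Givental transforms of rescalings of the GW theory of $\PP^1_{2,2,2,2}$. For FJRW theories the criterion becomes simpler. The polynomial need not be invertible and the group need not be maximal.

\begin{corollary}\label{c1}
Let $\La$ be an FJRW theory that satisfies Definition \ref{def}, and suppose that $G\neq0$. Then $\Delta\neq0$, $e_2(0)=0$, and exactly one of $\langle P,P\rangle_{1,2}$, $\langle P,P,P\rangle_{1,3}$ is non-zero. We have $j(\La)=1728$ in the first case and $j(\La)=0$ in the second. Up to rescaling $\La$ is determined by $(\mu,j(\La))$. If $\mu\neq6$, it is mirror to the simple elliptic singularity with these invariants.
\end{corollary}

Now let $W_\si$, $0<|\si|<\epsilon$, be any holomorphic family of simple elliptic singularities. The $j$-invariant of $C_{W_\si}$ has a limit $j_0\in\CC\cup\{\infty\}$. Let $\si$ tend to $0$ along a ray. We call $0$ an \emph{FJRW point} if, for some flat family of classes $A$ and in suitable graded frames, $\La^{\rm SG}(W_\si,A)$ converges to an FJRW theory with $G\neq0$. We call it a \emph{GW point} if, for some such $A$, the theory $\La^{\rm SG}(W_\si,A)$ is the GW theory of an elliptic orbifold line with Novikov variable $q(\si)\to0$.

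\begin{theorem}\label{t2}
For every family $W_\si$ as above the following holds.
\begin{itemize}
\item[a)] The point $0$ is an FJRW point if and only if $j_0\in\{0,1728\}$, and a GW point if and only if $j_0=\infty$. Up to rescaling, the theories so obtained correspond bijectively to the nine pairs $(\mu,j_0)$.
\item[b)] One of these two cases occurs whenever the monodromy on $H_1(C_{W_\si},\ZZ)$ is not $\pm1$. One of them also occurs at every special point considered in \cite{MS}.
\end{itemize}
\end{theorem}

Theorem \ref{t2} contains the conjecture of \cite{MS} as a special case, with isomorphisms of CohFTs in place of equalities of potentials.

\begin{remark}
We do not classify the theories with $\Delta=0$ beyond Theorem \ref{t1} a). They exist in every rank, since any suitably graded Frobenius algebra gives a topological theory with $G=0$. We do not treat odd classes or rank $2$, and we do not evaluate the correlators of Corollary \ref{c1} in new examples.
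\end{remark}

\subsection{Plan of the paper}
Section \ref{sec:2} collects general properties, including the M\"obius symmetry of \cite{Du,MR,Ba}. In Section \ref{sec:3} we compute $G$ for theories that are nowhere semisimple. Such a Frobenius manifold is ruled by null lines, and we evaluate Getzler's relation along them. Getzler's relation was solved in the semisimple case by Dubrovin--Zhang \cite{DZ}. Li--Shen--Zhou \cite{LSZ} used a different tautological relation to constrain the genus-one series of the Fermat cubic.

In Section \ref{sec:4} we treat semisimple theories by inverting the period map of the intersection form. This reverses the constructions of Looijenga, Saito and Satake \cite{Lo1,Lo2,Sa2,Sat}. For polynomial Frobenius manifolds with positive weights the corresponding statement is Hertling's theorem \cite[Theorem 5.25]{He}. Morrison--Strachan \cite{MoS} classified polynomial modular Frobenius manifolds in dimensions $3$ and $4$. Theorem \ref{t1} is proved in Section \ref{sec:models}, and its consequences in Section \ref{sec:6}.

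\section{CohFTs of central charge one}\label{sec:2}

\subsection{The potentials in genus 0 and 1}
Let $H'=\bigoplus_{0<d<1}H^d$, let $m=\mu-2\geq1$ be its dimension, and let $(\ ,\ )$ be the restriction of $\eta$ to $H'$. We write a point of $H$ as $t_0\one+x+sP$, where $x\in H'$ has homogeneous coordinates $t_1,\dots,t_m$. A coordinate dual to a vector of degree $d$ has weight $1-d$. Thus $t_0$ has weight $w_0=1$, the other $t_i$ have weights $w_i\in(0,1)$, and $s$ has weight $0$. The Euler field is $E=\sum_{i=0}^m w_it_i\pd_i$. By the degree axiom the primary potential of genus $1$ is $G(s)$, and that of genus $0$ is
\begin{equation}\label{F}
F=\tfrac12t_0^2s+\tfrac12t_0(x,x)+f(s,x),
\end{equation}
where $f$ is a polynomial in $x$ of weight $2$ with coefficients in $\CC[[s]]$.

We write $\bullet$ for the multiplication and $F_k$ for the tensor of $k$-th derivatives of $F$. Gradients $\nabla$, Laplacians $\Box$ and complete contractions $|\cdot|^2$ are taken with respect to the bilinear form $\eta$. Put $T=\Box F$, so that $dT(v)=\tr(v\bullet)$. Since $\nabla G=G'\one$, Getzler's relation \cite{Ge}, in the form used in \cite{DZ}, says that for every tangent vector $z$
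\begin{multline}\label{getzler}
\big(3\eta(z,z)^2-4\eta(z\bullet z,z)\,\eta(z,\one)\big)G''+2F_4(z,z,z,z)\,G'\\
+\tfrac16F_4(z,z,z,\nabla_z\nabla T)+\tfrac1{24}F_5(z,z,z,z,\nabla T)-\tfrac14|F_4(z,z,\cdot,\cdot)|^2=0.
\end{multline}

\begin{lemma}
The series $f$ and $G$ converge for $s$ in a disc $S$ around $0$.
\end{lemma}
\begin{proof}
Take $v\in H'$ with $(v,v)=1$. The identity $\eta(P\bullet P,v\bullet v)=\eta(P\bullet v,P\bullet v)$ reads
$$f_{sss}=(\nabla_xf_{sv},\nabla_xf_{sv})-(\nabla_xf_{ss},\nabla_xf_{vv}).$$
This is a polynomial system of ordinary differential equations, solved for the highest derivatives, for the finitely many coefficients of $f$. Hence $f$ converges. Equation \eqref{getzler} with $z=v$ and $t_0=x=0$ is then a non-singular linear equation for $G'$ with analytic coefficients.
\end{proof}

We obtain a Frobenius manifold $M=S\times\CC^{m+1}$. We write $S^*=S\setminus\{0\}$, denote the slices by $M_s$, and shrink $S$ when necessary. The theory is \emph{generically semisimple} if $M$ has a semisimple point.

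\subsection{Eigenvalues of the Euler field}
The function $\delta=\det(E\bullet)$ is a monic polynomial in $t_0$ of degree $\mu$, and it has weight $\mu$. Let $\mathscr{D}(s,x)$ be the discriminant in $t_0$ of its square-free part. We may assume that $\mathscr{D}(s,\cdot)\not\equiv0$ for $s\in S^*$. On $U=\{\mathscr{D}\neq0\}$ the distinct eigenvalues $u_a$ of $E\bullet$ are locally holomorphic, with constant multiplicities $\mu_a$.

\begin{lemma}\label{char}
On $U$ the generalized eigenspace of $u_a$ is a local algebra. Its character is $du_a$ and its socle is spanned by $\nabla u_a$. Consequently $dT=\sum\mu_a\,du_a$, and $\eta(\nabla u_a,\nabla u_b)\neq0$ if and only if $a=b$ and $\mu_a=1$.
\end{lemma}
\begin{proof}
Near a general point the decomposition of $TM$ into local algebras is holomorphic. Let $\Pi$ be the projector onto one factor and $\chi$ its character. Homogeneity gives $\pd_v(E\bullet)=v\bullet+[\nabla E,v\bullet]$. The operator $\Pi$ commutes with multiplication and $\pd_v\Pi$ is block off-diagonal. Hence $\pd_v\tr(\Pi\,E\bullet)=\tr(\Pi\,v\bullet)$, that is, $d(\chi(E))=\chi$. So different factors have different eigenvalues at a general point. By continuity $du_a(v)$ is the only eigenvalue of $v\bullet$ on the $a$-th generalized eigenspace throughout $U$. Finally $v\bullet\nabla u_a=du_a(v)\nabla u_a$ by the Frobenius property, and the socle lies in the maximal ideal exactly when $\mu_a>1$.
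\end{proof}

\subsection{Two symmetries}
Rescaling by $\kappa$ replaces the coordinate $s$ with $\kappa s$, so it multiplies $e_k(0)$ by $\kappa^{-k/2}$.

The second symmetry is known from \cite{MR,Ba}. Let $N(v)=\eta(v,\one)\one$. This operator is self-adjoint, kills $\one$ and lowers degrees by one. Hence the one-parameter subgroup of Givental's group generated by $zN$ acts on CohFTs of central charge one. We denote the action by $\La\mapsto\La^c$. By the dilaton equation, with a suitable choice of the sign of $c$, its infinitesimal action on the primary potentials is
$$\dot F=s\Big(s\pd_s+\sum t_i\pd_i-2\Big)F-\tfrac12(\pd_0F)^2,\qquad
\dot G=s\Big(sG'+\frac{\mu}{24}\Big)-\tfrac12\pd_0^2F .$$
Put $\rho=1-cs$. These equations integrate to
\begin{equation}\label{moeb}
f^c=\rho^2f\Big(\frac s\rho,\frac x\rho\Big)-\frac{c\,(x,x)^2}{8\rho},\qquad
G^c=G\Big(\frac s\rho\Big)+\frac\nu2\log\rho .
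\end{equation}
In genus $0$ this is Dubrovin's conformal symmetry (\cite[Appendix B]{Du}, \cite{Ba}). Namely, the map
\begin{equation}\label{conf}
(t_0,x,s)\mapsto\Big(t_0-\frac{c\,(x,x)}{2\rho},\ \frac x\rho,\ \frac s\rho\Big)
\end{equation}
from the Frobenius manifold of $\La^c$ to that of $\La$ preserves $\bullet$, $\one$ and $E$, and pulls $\eta$ back to $\rho^{-2}\eta$. Substituting \eqref{moeb} in \eqref{ek} we find
\begin{equation}\label{ekc}
e_2^c(0)=e_2(0)+12\nu c,\qquad e_4^c(0)=e_4(0),\qquad e_6^c(0)=e_6(0).
\end{equation}

\section{Theories that are nowhere semisimple}\label{sec:3}

In this section we prove the following statement.

\begin{theorem}\label{degenerate}
If $\La$ is not generically semisimple, then $G^c$ is linear for some $c\in\CC$. Consequently $\Delta=0$, and $G$ has the form given in Theorem \ref{t1} a).
\end{theorem}

The second sentence follows from the first by \eqref{moeb} and \eqref{ekc}, because a linear potential has $e_4=e_2^2$ and $e_6=e_2^3$.

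\subsection{A ruling by null lines}
By assumption some eigenvalue $u=u_a$ has $\mu_a\geq2$. Write $u=t_0+\varphi(s,x)$, and put $X=\nabla u$. Let $B=\nabla X$ be the Hessian of $u$, viewed as a self-adjoint operator or as a bilinear form. By Lemma \ref{char},
\begin{equation}\label{Xfacts}
\eta(X,X)=0,\quad BX=B\one=0,\quad X(s)=\eta(X,\one)=1,\quad X(u_b)=0\ \text{ for all }b.
\end{equation}
The map $v\mapsto v-\varphi_v\one$ identifies $H'$ isometrically with $X^\perp/\CC X$. The operator induced by $B$ on this quotient is the Hessian $\bar B$ of $\varphi$ with respect to $x$.

\begin{lemma}\label{const}
The eigenvalues of $\bar B$ have the form $c_k/(1+c_ks)$ with constants $c_k$.
\end{lemma}
\begin{proof}
Fix $s_1\in S^*$ and $p\in U\cap M_{s_1}$. Since $\nabla_XX=0$, the integral curve of $X$ through $p$ is the line $p+(s-s_1)X(p)$. All eigenvalues $u_b$ are constant on it near $p$. Hence $\mathscr{D}$ is constant on the line for all $s\in S$. The line therefore stays in $U$, and $u$ continues holomorphically along it.

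Differentiating the equation $\varphi_s+\frac12(\nabla_x\varphi,\nabla_x\varphi)=0$ twice gives $X(\bar B)=-\bar B^2$. So along the line
\begin{equation}\label{riccati}
\bar B\cdot\big(1+(s-s_1)\bar B(p)\big)=\bar B(p),\qquad s\in S.
\end{equation}
This forces $1+(s-s_1)\bar B(p)$ to be invertible for all $s\in S$. The eigenvalues of $\bar B(p)$ are thus bounded by $1/\operatorname{dist}(s_1,\pd S)$, for every $p$ and every branch of $u$. They are algebraic functions on the affine space $M_{s_1}$, so they are constant on it. Their dependence on $s$ is given by \eqref{riccati}, and there is no pole at $s=0$.
\end{proof}

Differentiating $F_3(X,v,w)=du(v)\,du(w)$ in the direction $y$ gives
\begin{equation}\label{F4}
F_4(X,v,w,y)=-F_3(v,w,By)+B(y,v)\,du(w)+B(y,w)\,du(v).
\end{equation}
The tensor $F_3$ induces on $X^\perp/\CC X\cong H'$ the cubic form
\begin{equation}\label{cubic}
C(v,w,y)=f_{vwy}-\varphi_v\,(w,y)-\varphi_w\,(v,y)-\varphi_y\,(v,w).
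\end{equation}
By \eqref{F4}, $C(v,w,\bar By)$ is symmetric in $v,w,y$. In particular $\bar B$ commutes with the action of the tangent algebra on $X^\perp/\CC X$.

\begin{lemma}\label{single}
The operator $\bar B$ has only one eigenvalue.
\end{lemma}
\begin{proof}
We work on one slice. Suppose that $b_1\neq b_2$ are eigenvalues. Let $V_1,V_2$ be the generalized eigenspaces, $m_1,m_2$ their dimensions and $\Pi_1,\Pi_2$ the spectral projectors. Let $v$ and $w$ run over orthonormal bases of $V_1$ and $V_2$ at a given point. The fourth derivatives of $f$ cancel in the following difference, so \eqref{cubic} gives
\begin{equation}\label{cartan}
\sum_{v,w}\big((\pd_wC)(v,v,w)-(\pd_vC)(v,w,w)\big)=m_1m_2(b_1-b_2).
\end{equation}
The symmetry of $C(\cdot,\cdot,\bar B\,\cdot)$ implies $C(\Pi_1\cdot,\Pi_2\cdot,\cdot)=0$. Differentiating this identity, we get
$$(\pd_wC)(v,v,w)=-C\big(v,v,(\pd_w\Pi_2)w\big).$$
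Let $R(\zeta)=(\zeta-\bar B)^{-1}$. Integrating over a small circle around $b_2$, we have
$$\sum_w(\pd_w\Pi_2)w=\frac1{2\pi i}\oint R(\zeta)\sum_w(\pd_w\bar B)R(\zeta)w\ d\zeta .$$
The third derivatives of $\varphi$ are symmetric. Hence the product of the inner sum with a vector $y$ is $\tr(\Pi_2R(\zeta)\,\pd_y\bar B)$. By Lemma \ref{const} we have $\Pi_2R(\zeta)=h'(\bar B)$ for a polynomial $h$ that does not depend on $x$. The trace is therefore $\pd_y\tr h(\bar B)=0$. So the first terms in \eqref{cartan} add up to zero. The same holds for the second terms, which is a contradiction.
\end{proof}

Let $c/(1+cs)$ be the eigenvalue of $\bar B$. By \eqref{conf}, the corresponding operator for $\La^c$ has the single eigenvalue $0$. We replace $\La$ with $\La^c$ and assume from now on that $\bar B$ is nilpotent. We work on a small open subset of $U$, and write $B_b$ for the Hessian of $u_b$.

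\begin{lemma}\label{nilp}
We have $\tr\big((v\bullet)B\big)=0$ for all $v$, and $B\nabla u_b=B_bX=0$ for all $b$.
\end{lemma}
\begin{proof}
Both $B$ and $v\bullet$ preserve the flag $\CC X\subset X^\perp\subset TM$. On the outer quotients $B$ is zero. On the middle quotient it is nilpotent and commutes with $v\bullet$. This proves the first claim.

For $b\neq a$, the vector $\nabla u_b$ spans the common eigenspace with character $du_b$ in $X^\perp/\CC X$. The nilpotent operator $\bar B$ preserves this line, so $B\nabla u_b\in\CC X$. Pairing with $\one$ and using \eqref{Xfacts} gives $B\nabla u_b=0$. Differentiating $\eta(X,\nabla u_b)=0$ gives $B_bX=-B\nabla u_b=0$. The case $b=a$ is part of \eqref{Xfacts}.
\end{proof}

\subsection{Proof of Theorem \ref{degenerate}}
We have to show that $G''=0$.

\emph{Case 1: $\mu_b=1$ for some $b$.} Put $Y=\nabla u_b$, so that $\eta(Y,Y)\neq0$ and $Y\bullet Y=\eta(Y,Y)Y$. Note that $X\bullet X=X\bullet Y=0$. Since $BY=0$, formula \eqref{F4} gives
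$$F_4(X,Y,\cdot,\cdot)=0.$$
Differentiating $F_4(X,Y,Y,\cdot)=0$ along $Y$, and using the same two facts, gives $F_5(X,Y,Y,Y,\cdot)=0$. Moreover $\nabla_X\nabla T=0$ by Lemmas \ref{char} and \ref{nilp}. Now put $z=Y+\la X$ in \eqref{getzler} and take the coefficient of $\la$. Every term but the first one vanishes, and we are left with $-4\eta(Y,Y)^2G''=0$.

\emph{Case 2: $\mu_b\geq2$ for all $b$.} Lemma \ref{single} applies to every $u_b$. For $b\neq a$ the vector $X$ is non-zero in $(\nabla u_b)^\perp/\CC\nabla u_b$ and is killed by $B_b$. Hence all $B_b$ are nilpotent, and Lemma \ref{nilp} holds for each of them. Summing over $b$ and using Lemma \ref{char}, we get
$$\Box T=0,\qquad|\nabla T|^2=0,\qquad\tr\big((v\bullet)\nabla^2T\big)=0\ \text{ for all }v.$$
Applying $\Box$ to the second identity gives $|\nabla^2T|^2=0$. The divergence of the third identity is $|\nabla^2T|^2+\langle F_3,\nabla^3T\rangle=0$, where the brackets denote the complete contraction. So $\langle F_3,\nabla^3T\rangle=0$. Associativity gives $|F_3|^2=|\nabla T|^2=0$, and hence
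$$0=\tfrac12\Box|F_3|^2=|F_4|^2+\langle F_3,\nabla^3T\rangle=|F_4|^2 .$$

Restrict \eqref{getzler} to $z\in H'$, and apply twice the Laplacian of $H'$ in the variable $z$. The first term becomes $24m(m+2)G''$. The tensors $F_4$, $F_5$ and $\nabla^2T$ vanish when one argument is $\one$, so in the other terms contraction over $H'$ agrees with contraction over $H$. These terms become a linear combination of
$$G'\,\Box T,\qquad|\nabla^2T|^2,\qquad\eta(\nabla T,\nabla\Box T),\qquad|F_4|^2 ,$$
all of which are zero. Since $m\geq1$, we get $G''=0$. \qed

\section{The period map of a semisimple theory}\label{sec:4}

In this section $\La$ is generically semisimple. Our aim is to attach to it a root system and a lattice, and to show that they determine it. We use three known results.

\begin{itemize}
\item[(T)] The formal shift of $\La$ to a point of $M$ is given by Givental's formula. In particular $\La$ is determined by $M$. This is Teleman's theorem \cite{Te}, applied over the algebraic closure of the field of formal functions as in \cite{CI}.
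\item[(DZ)] A solution of Getzler's relation with $E(G)$ constant is, up to a constant, the $G$-function of $M$. In conformal dimension one it satisfies $E(G)=\frac{\mu}{48}-\frac14\sum(d-\frac12)^2$, where $d$ runs over the degrees of a homogeneous basis \cite[Theorem 3]{DZ}.
\item[(H)] Near a point where the multiplication has type $I_2(k)\times A_1^{\mu-2}$ with $k\geq3$, the $G$-function is holomorphic only if $k=3$ \cite[Theorem 14.6]{He}.
\end{itemize}

We have $E(G)=0$, and the degrees $0$ and $1$ contribute $\frac12$ to the sum in (DZ). Hence $\mu\geq6$, that is, $m\geq4$.

\subsection{Monodromy}
Let $D=\{\delta=0\}$. The intersection form $g(v,w)=\eta(E^{-1}\bullet v,w)$ is a flat holomorphic metric on $M\setminus D$, and the inverse tensors satisfy $\mathcal{L}_{\one}g^{-1}=\eta^{-1}$ (see \cite[Lecture 3]{Du}). In conformal dimension one $E$ is a Killing field of $g$, and $g(E,\cdot)=ds$. Hence $E$ is parallel and null. We can therefore choose multivalued flat coordinates $(s,z,\xi)\in\CC\times V\times\CC$, where $V=\CC^m$ has the standard form $(\ ,\ )$, such that
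$$g=2\,ds\,d\xi+(dz,dz),\qquad E=\pd_\xi .$$
They define the \emph{period map}. Its monodromy group $\Gamma$ consists of affine isometries that preserve the function $s$. Let $\cW\subset O(V)$ be the group of their linear parts on $V$.

In canonical coordinates $g=\sum\eta(\pd_{u_a},\pd_{u_a})\,du_a^2/u_a$. So over $D\cap U$ the metric $g$ extends to a non-degenerate metric on the double cover $r^2=\delta$, and the deck involution is a reflection. Hence the monodromy of a meridian of $D$ is the reflection in a hyperplane $\{\ell=0\}$, which we call a \emph{mirror}. Here
$$\ell=(\alpha,z)+a+bs,\qquad(\alpha,\alpha)=2 .$$
Let $\cR$ be the set of all these functions $\ell$, with both signs. We call the vectors $\alpha$ \emph{roots}.

Take a $t_0$-line contained in $U\cap M_s$. The $\mu$ meridians in this line generate both $\pi_1(M_s\setminus D)$ and $\pi_1(M\setminus D)$. Indeed, projection along $t_0$ is a fibration over $\{\mathscr{D}\neq0\}$, and it has a continuous section $t_0\gg0$ over the whole base, which is contractible. Thus $\Gamma$ is generated by $\mu$ reflections, every mirror is conjugate to one of theirs, and every slice with $s\in S^*$ has monodromy group $\Gamma$.

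\subsection{A flat projective variety}\label{flat}
Fix $s\in S^*$. Let $a_0,\dots,a_m$ be the coprime positive integers proportional to $w_0,\dots,w_m$. The pairing shows that $\sum w_i=\mu/2$. So $\CC^*$ acts on
$$\widehat Y=\{r^2=\delta\}\subset M_s\times\CC$$
with weight $a_i$ on $t_i$ and weight $\sum a_i$ on $r$. This hypersurface is normal, because $\delta|_{M_s}$ is square-free. The quotient $Y=(\widehat Y\setminus0)/\CC^*$ is a normal projective variety of dimension $m$. It is a double cover of $\PP=\PP(a_0,\dots,a_m)$, with involution $\iota$.

The volume form $dt_0\cdots dt_m/r$ is invariant, so no non-trivial element of $\CC^*$ fixes a divisor of $\widehat Y$ pointwise. Let $\widehat Y^0$ be the set of points with trivial stabilizer that do not lie over $D\setminus U$, and let $Y^0=\widehat Y^0/\CC^*$. These sets are smooth, and their complements have codimension at least $2$. Since $E^\perp$ is the tangent bundle of the slice, $g$ induces the flat metric $(dz,dz)$ on $Y^0$. Its holonomy group has index at most $2$ in $\cW$.

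We measure degrees on a general complete intersection curve $\cC\subset Y^0$ of high degree, for a polarization pulled back from $\PP$. The cotangent bundle $\Omega$ of $Y^0$ is self-dual, so it has degree $0$.

\begin{lemma}\label{stable}
The bundle $\Omega$ is semistable, and $\cW$ acts irreducibly on $V$.
\end{lemma}
\begin{proof}
We start with an observation. Let $\cF\subset\Omega$ be a non-zero saturated $\iota$-invariant subsheaf, and suppose that $\iota$ acts trivially on its fibres at general points of $\{r=0\}$. Near such points the pull-back of $\cF$ to $\widehat Y^0$ is generated by $\iota$-invariant $1$-forms, and these come from $M_s$. So outside codimension $2$ the sheaf $\cF$ embeds in $\bigoplus_i\cO(-a_i)\,dt_i$. Hence $\deg\cF<0$.

Suppose that $\Omega$ is not semistable. Its maximal destabilizing subsheaf $\cF$ is $\iota$-invariant and has positive degree. The metric gives a map $\cF\to\cF^*$, which vanishes for reasons of slope. So $\cF$ is isotropic. Along $\{r=0\}$ the involution is a reflection whose $(-1)$-eigenline is not isotropic. Hence it acts trivially on the fibres of $\cF$, which contradicts the observation.

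A non-zero $\cW$-invariant vector would give an $\iota$-invariant parallel $1$-form, and the observation excludes this too. So the roots span $V$. Divide them into classes under the equivalence relation generated by non-orthogonality. Then $V$ is the orthogonal direct sum of the spans of the classes. Each summand is irreducible, since an invariant subspace contains every root to which it is not orthogonal.

The projector onto one summand is an $\iota$-invariant endomorphism of $\Omega$, so it preserves the invariant $1$-forms. Dually, it gives a $\CC^*$-equivariant idempotent endomorphism $\Pi$ of $TM_s/\cO E$ outside codimension $2$, and then on $M_s\setminus0$ by Hartogs' theorem. Since $H^1(M_s\setminus0,\cO)=0$, it lifts to an equivariant polynomial endomorphism $\widetilde\Pi$ of $TM_s$ with $\widetilde\Pi E=kE$. The function $k$ has weight $0$, so it is constant. Comparing linear terms gives $\widetilde\Pi(0)=k\cdot\mathrm{Id}$. The characteristic polynomial of $\widetilde\Pi$ also has coefficients of weight $0$. Hence $k$ is the only eigenvalue of $\Pi$, and there is only one summand.
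\end{proof}

The slope argument in the next proof is familiar for Higgs bundles on Calabi--Yau manifolds; see \cite{BBGL}.

\begin{lemma}\label{unitary}
The group $\cW$ preserves a positive definite Hermitian form on $V$.
\end{lemma}
\begin{proof}
We may assume that $\cW$ is infinite. The exterior powers of an irreducible representation generated by finitely many orthogonal reflections are irreducible. This is Steinberg's theorem, in the form proved in \cite{Hu}. The Lie algebra of the Zariski closure of $\cW$ is a non-zero submodule of $\mathfrak{so}(V)=\bigwedge^2V$, so it equals $\mathfrak{so}(V)$. As $m\geq3$, every subgroup of finite index in $\cW$ is irreducible.

An irreducible local system on a smooth quasi-projective variety has a pluriharmonic metric \cite{JZ,Mo}. Let $\theta\colon\cV\to\cV\otimes\Omega$ be the resulting Higgs bundle for the local system $V$ on $Y^0$. The map $\pi_1(\cC)\to\pi_1(Y^0)$ is onto by the Lefschetz theorem \cite{GM}. Hence the induced Higgs bundle on any connected finite \'etale cover of $\cC$ is stable of degree $0$ \cite{Si}. The bundle $\Omega|_\cC$ is semistable of degree $0$ by Lemma \ref{stable} and Flenner's restriction theorem \cite{Fl}. It follows that the maximal destabilizing subbundle of $\cV|_\cC$ is $\theta$-invariant. Therefore $\cV|_\cC$ is semistable.

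Semistable bundles of degree $0$ on $\cC$ form an abelian category that is closed under tensor products and duals, and its morphisms have constant rank. The commutative subalgebra $\mathcal{A}\subset\operatorname{End}\cV|_\cC$ generated by $1$ and $\theta(\Omega^*|_\cC)$ belongs to this category. So does the kernel $\mathcal{N}$ of the form $\tr(ab)$ on $\mathcal{A}$, which is the nilradical in every fibre. Then $\mathcal{N}\cV|_\cC$ is a proper $\theta$-invariant subbundle of degree $0$, so $\mathcal{N}=0$. Hence $\mathcal{A}$ splits into copies of $\cO$ on a connected finite \'etale cover. Its idempotents decompose the Higgs bundle there, so $\mathcal{A}=\cO$.

The curves $\cC$ cover a dense set, so $\theta$ is scalar. The holonomy therefore preserves the harmonic metric up to a positive factor. The factor is $1$ because determinants are $\pm1$. The holonomy has finite index in $\cW$, and averaging completes the proof.
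\end{proof}

\begin{lemma}\label{abelian}
There is a finite morphism from an abelian variety onto $Y$ that is \'etale over $Y^0$.
\end{lemma}
\begin{proof}
Lemma \ref{unitary} gives an $\iota$-invariant flat K\"ahler form $\omega$ on $Y^0$. Its local potentials can be chosen $\iota$-invariant. So it descends to a closed positive $(1,1)$-current with continuous potentials on $Y^0/\iota\subset\PP$. Pull this current back by the finite map $\PP^m\to\PP$ given by $t_i=y_i^{a_i}$. The result is defined outside codimension $2$, so it extends to a closed positive current on $\PP^m$ \cite{Ha}. The $m$-th power of the absolutely continuous part of such a current has finite mass \cite{Bo}. Our current is smooth on a Zariski open set, so $\int_{Y^0}\omega^m<\infty$.

The section $(dz_1\cdots dz_m)^{2}$ trivializes $2K_Y$, and $\omega^m$ is a constant multiple of its absolute value. Finiteness of the integral says that all discrepancies of $Y$ exceed $-1$, that is, $Y$ is klt. The flat holomorphic metric extends to the smooth locus of $Y$ by Hartogs' theorem. By \cite[Corollary 1.16]{GKP}, a projective klt variety whose smooth locus has flat tangent bundle has a finite cover by an abelian variety that is \'etale in codimension one. By purity of the branch locus the cover is \'etale over $Y^0$.
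\end{proof}

\subsection{Inversion of the period map}

\begin{lemma}\label{inverse}
The group $\cW$ is finite, and for $s\in S^*$ the group $\Gamma$ acts on $\{s\}\times V$ through a discrete cocompact group. There is a $\Gamma$-invariant holomorphic map $\Phi\colon S^*\times V\times\CC\to M$, inverse to the period map, with the following properties.
\begin{itemize}
\item[a)] The Jacobian of $\Phi$ vanishes exactly on the mirrors, to first order. Its square is a constant multiple of $\delta\circ\Phi$.
\item[b)] For fixed $s$, pull-back identifies the polynomials of weight $w$ on $M_s$ with the $\Gamma$-invariant entire functions $h(z,\xi)$ such that $\pd_\xi h=wh$.
\end{itemize}
\end{lemma}
\begin{proof}
Fix $s$. The metric $(dz,dz)$ extends to the abelian variety of Lemma \ref{abelian}, where it has constant coefficients. Hence $z$ identifies the universal cover of $Y^0$ with $V\setminus Z$, where $Z$ is analytic of codimension at least $2$. The deck group contains a full lattice of translations with finite index. This proves the first sentence.

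The flow of $E$ translates $\xi$, and it is transitive on the fibres of the universal cover of $\widehat Y^0$ over $V\setminus Z$. So $(z,\xi)$ identifies this cover with $(V\setminus Z)\times\CC$. The projection to $M_s=\CC^{m+1}$ extends by Hartogs' theorem to an entire map $\Phi_s$. By analytic continuation $\Phi_s$ inverts every branch of the period map, so it is $\Gamma$-invariant. The resulting map $\Phi$ is entire on every slice, and near some point of every slice it is jointly holomorphic by the inverse function theorem. By Hartogs' lemma it is holomorphic.

The volume form of $g$ is a constant multiple of $\delta^{-1/2}ds\,dt_0\cdots dt_m$. So the Jacobian is a constant multiple of the pull-back of $r$. This function has simple zeros on $\widehat Y^0$, and its zero divisor lifts to the mirrors. This proves a). A function $h$ as in b) defines a single-valued function on $M_s\setminus D$ that is bounded near the points of $D\cap U$. It extends to an entire function of weight $w$, which is a polynomial.
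\end{proof}

\begin{lemma}\label{ade}
The roots form an irreducible simply laced root system.
\end{lemma}
\begin{proof}
Since $\cW$ is finite, the roots lie in a Euclidean real form of $V$. Take two mirrors with non-proportional roots, and a general point $\tilde p$ of their intersection. The mirrors through $\tilde p$ define a dihedral group, of order $2k$ say. It is enough to show that $k\leq3$. So assume that $k\geq3$.

By Lemma \ref{inverse} a), $\Phi$ induces a local isomorphism from the quotient by this dihedral group onto a neighbourhood of $p=\Phi(\tilde p)$. Hence $\delta$ is a unit times $y_1^2-y_2^k$ in suitable local coordinates. The conormals of $D$ tend to $dy_1$ at $p$. They are spanned by characters $du_a$, which are bounded and take the value $1$ on $\one$. So $dy_1(\one)\neq0$, and $0$ is an eigenvalue of $E\bullet$ at $p$ of multiplicity exactly $2$.

By \cite[Theorem 2.11]{He} the germ $(M,p)$, with its multiplication and Euler field, is a product $M_1\times M_2$, where $M_1$ is the two-dimensional factor belonging to this eigenvalue. The divisor $D$ is the product of the discriminant of $M_1$ with $M_2$. By the classification in dimension two \cite[Theorem 4.7]{He}, a generically semisimple germ with discriminant $y_1^2=y_2^k$ has type $I_2(k)$. Moving to a semisimple point of $M_2$, we find a point of type $I_2(k)\times A_1^{\mu-2}$. The function $G$ is holomorphic on $M$, so (H) gives $k=3$.
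\end{proof}

Let $Q$ be the root lattice. Let $\fL$ be the set of differences $\ell-\ell'$, where $\ell,\ell'\in\cR$ have the same root. It consists of affine functions of $s$, and it does not depend on the choice of flat coordinates.

\begin{lemma}\label{lattice}
The root system is $D_4$, $E_6$, $E_7$ or $E_8$. Thus $\mu=6,8,9,10$ and $L:=1/\nu=2,3,4,6$. In suitable flat coordinates $\cR$ consists of all functions $(\alpha,z)+\la$ with $\alpha$ a root and $\la\in\fL$. The set $\fL$ is a group with a basis $\la_k=p_k+q_ks$ $(k=1,2)$ such that
\begin{equation}\label{adm}
p_2/p_1\in\HH,\qquad p_1q_2-p_2q_1=-2\pi iL .
\end{equation}
\end{lemma}
\begin{proof}
For $\gamma\in V$ and an affine function $\la(s)$, the map
\begin{equation}\label{transl}
z\mapsto z+\la\gamma,\qquad\xi\mapsto\xi-\la'\,(\gamma,z)-\tfrac12\la\la'\,(\gamma,\gamma)
\end{equation}
is an isometry. Using such changes of coordinates we arrange that $(\alpha,z)\in\cR$ for the simple roots, and hence for all roots. The group $\cW$ is transitive on roots, so the set of $\la$ with $(\alpha,z)+\la\in\cR$ does not depend on $\alpha$ and is stable under $\la\mapsto-\la$. If $(\alpha,\beta)=-1$, the reflection in $(\alpha,z)+\la$ takes $(\beta,z)+\tilde\la$ to $(\alpha+\beta,z)+\la+\tilde\la$. So this set is a group, and it equals $\fL$.

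Since $\Gamma$ is generated by $\mu$ reflections and products of roots are integers, the span $Q\oplus\fL$ of $\cR$ is generated by $\mu=m+2$ elements. Hence $\fL$ is free of rank at most $2$. By Lemma \ref{inverse} its values $\fL(s)$ form a lattice in $\CC$ for $s\in S^*$. So $\fL$ has a basis $\la_1,\la_2$ with $\tau=\la_2/\la_1\in\HH$ on $S^*$. Put $\varpi=p_1q_2-p_2q_1$.

The argument of the first paragraph also shows that $\Gamma$ is generated by $\cW$ and the maps \eqref{transl} with $\gamma=\alpha$ a root and $\la=\la_1,\la_2$. Fix $s\in S^*$, and put $\zeta=z/\la_1$ and $\tilde\xi=\xi+q_1(z,z)/(2\la_1)$. In these coordinates the two kinds of maps are
$$(\zeta,\tilde\xi)\mapsto(\zeta+\alpha,\tilde\xi),\qquad
(\zeta,\tilde\xi)\mapsto\big(\zeta+\tau\alpha,\ \tilde\xi-\varpi((\alpha,\zeta)+\tau)\big).$$
So a non-zero function $e^{w\tilde\xi}\vartheta(\zeta)$ is $\Gamma$-invariant exactly when $k=-w\varpi/(2\pi i)$ is an integer and $\vartheta$ is a $\cW$-invariant theta function of level $k$ for $Q$. If $\varpi=0$, then $\vartheta$ is constant, which contradicts Lemma \ref{inverse} b). Thus $\varpi\neq0$.

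The invariant theta functions of level $k$ have a basis indexed by the dominant weights of level $k$ (see \cite{Lo1}). Their Hilbert series is therefore $\prod_{i=0}^m(1-y^{n_i})^{-1}$, where the $n_i$ are the marks of the affine Dynkin diagram. By Lemma \ref{inverse} b), the weights $w_i$ are the numbers $-2\pi i\,n_i/\varpi$ in some order. The largest weight is $1$ and it occurs only once. This leaves $D_4,E_6,E_7,E_8$, whose largest marks are $2,3,4,6$, and it gives $\varpi=-2\pi iL$. Finally $\tau$ is a non-constant M\"obius map that takes $S^*$ into $\HH$, so $\tau(0)\in\HH$.
\end{proof}

The normalization of the unit field in the next proof is due to Saito \cite{Sa2}.

\begin{lemma}\label{unique}
A generically semisimple theory is determined by $\mu$ and $\fL$.
\end{lemma}
\begin{proof}
Suppose that $M$ and $M'$ have the same $\mu$ and $\fL$. By Lemma \ref{lattice} we may assume that they have the same group $\Gamma$. The period map of $M$ followed by $\Phi'$ is then single-valued over $S^*$. It is bounded near $D\cap U$, so it extends across $D$. By symmetry it is an isomorphism over $S^*$, and it preserves $s$, $g$ and $E$.

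Under this isomorphism the unit field of $M'$ becomes a vector field of weight $-1$ on $M$. Since $w_i<1$ for $i>0$, it equals $h(s)\one$ for some function $h$. From $g^{-1}(ds)=E$, $\eta^{-1}(ds)=\one$ and $[\one,E]=\one$ we get
$$\mathcal{L}_{h\one}\,g^{-1}=h\,\eta^{-1}-h'(\one\otimes E+E\otimes\one),\qquad
\mathcal{L}_{h\one}^2\,g^{-1}=-4hh'\,\one\otimes\one .$$
The second expression vanishes on the Frobenius manifold $M'$, so $h$ is constant. After composing with the flow of $E$ we have $h=1$. The isomorphism now preserves $\eta$ and the operator $E\bullet$. It preserves $\bullet$ as well, because $E$ generates the tangent algebra on $U$. It is affine in flat coordinates and preserves $E$ and $s$, so it is a graded linear map. It identifies the potentials \eqref{F}, and (T) completes the proof.
\end{proof}

\section{Geometric models and the mirror theorem}\label{sec:models}

\subsection{The four models}
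Let $\mu=8,9,10$, and choose a primitive integral class $A_0\in H_1(C_W,\ZZ)$. The form $d^3\mathbf{x}/\pi_{A_0}$ defines a Frobenius structure $M^\mu$ of the form \eqref{F} on the deformation space $\HH\times\CC^{\mu-1}$. The coordinate $s$ is an affine function of the modulus $\tau$ of $C_W$. The functions $\ell\in\cR$ are, up to one constant factor, the periods of the vanishing cycles. These cycles form an elliptic root system whose radical consists of the tubes over $H_1(C_W,\ZZ)$; see \cite{Lo2,Sa1,MR}. Hence
\begin{equation}\label{modellattice}
\fL=\la_1(\ZZ+\tau\ZZ)\quad\text{with $\la_1$ constant.}
\end{equation}
Let $M^6$ be the orbit space of the elliptic Weyl group of type $D_4^{(1,1)}$ \cite{Sa2,Sat}. It satisfies \eqref{modellattice} by construction. In all four cases the discriminant is reduced on each slice, so each slice contains semisimple points.

Let $\cX_\mu$ be $\PP^1_{2,2,2,2}$, $\PP^1_{3,3,3}$, $\PP^1_{4,4,2}$, $\PP^1_{6,3,2}$ for $\mu=6,8,9,10$. We use the genus-$0$ mirror theorem of \cite{ST,KS,MR,MS}. It says that, after a constant normalization of the metric, $M^\mu$ is the quantum cohomology of $\cX_\mu$, with $P$ the point class and $q=e^{2\pi i\tau/L}$. Thus $d\tau/ds=L/(2\pi i)$, and \eqref{adm} gives $\la_1=\pm2\pi$.

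By the degree axiom the classes of the shifted GW theory are polynomials in $x$ with coefficients that are power series in $q$. By (T) they agree with Givental's formula, which is meromorphic for $|q|<1$ and holomorphic at semisimple points. Every slice contains such points, so the series converge for $|q|<1$. We obtain a generically semisimple CohFT $\La^\mu_\tau$ of central charge one for each $\tau\in\HH$. Its lattice has the basis $2\pi$, $2\pi\tau-iLs$.

\begin{lemma}\label{exist}
Let $\mu\in\{6,8,9,10\}$. Every lattice satisfying \eqref{adm} belongs to a theory obtained from some $\La^\mu_\tau$ by rescaling and by $\La\mapsto\La^c$. For $\mu\neq6$ these theories are exactly the theories $\La^{\rm SG}(W,A)$, and $C_W\cong\CC/\fL(0)$.
\end{lemma}
\begin{proof}
Both operations multiply $g$ by the same factor as $\eta$. For the second operation, new flat coordinates are given by \eqref{conf} with $(\xi,z)$ in place of $(t_0,x)$. So the operations act on $\fL$ by
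\begin{equation}\label{act}
(p_k,q_k)\mapsto(\kappa^{1/2}p_k,\ \kappa^{-1/2}q_k),\qquad(p_k,q_k)\mapsto(p_k,\ q_k-cp_k).
\end{equation}
They bring any basis satisfying \eqref{adm} to one with $(p_1,q_1)=(2\pi,0)$. This proves the first claim.

Replacing $A_0$ with $A$ keeps the multiplication and divides the metric by $(\pi_A/\pi_{A_0})^2$. The ratio $\pi_A/\pi_{A_0}$ is an arbitrary affine function of $s$ that does not vanish at the given point. Hence the Frobenius manifolds of our theories are exactly Saito's. By (T) the formal shift of such a theory is given by Givental's formula. A formal power series that is meromorphic converges. So the Saito--Givental CohFT extends holomorphically to the point $W$, and its value there is our theory.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}
Let $\Ei_2,\Ei_4,\Ei_6$ be the Eisenstein series with constant term $1$. For a lattice satisfying \eqref{adm} put $\tau=p_2/p_1$ and
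$$\varepsilon_2=\Big(\frac{2\pi}{p_1}\Big)^2\Ei_2(\tau)-\frac{12\,q_1}{L\,p_1},\qquad
\varepsilon_k=\Big(\frac{2\pi}{p_1}\Big)^k\Ei_k(\tau)\quad(k=4,6).$$
These numbers do not depend on the basis. Indeed, $\varepsilon_4$ and $\varepsilon_6$ are the classical invariants of the lattice $\fL(0)$, and $L\varepsilon_2$ is the logarithmic derivative at $s=0$ of the discriminant of $\fL(s)$. Lattices $\fL(0)\subset\CC$ correspond bijectively to pairs with $\varepsilon_4^3\neq\varepsilon_6^2$. For fixed $p_1,p_2$ the solutions $(q_1,q_2)$ of \eqref{adm} form a line, on which $\varepsilon_2$ is an affine coordinate. By Lemmas \ref{lattice}, \ref{unique} and \ref{exist}, the data $(\mu;\varepsilon_2,\varepsilon_4,\varepsilon_6)$ therefore give a bijection from the isomorphism classes of generically semisimple theories onto the set in part c).

We claim that $e_k(0)=\varepsilon_k$. By \eqref{ekc} and \eqref{act} the two sides transform in the same way under both operations. In particular, for fixed $\mu$ the difference $e_2(0)-\varepsilon_2$ depends only on the lattice $\fL(0)$, and it is homogeneous of degree $-2$. For $\La_\tau^\mu$ this difference is a convergent power series in $q$. It is thus a holomorphic modular form of weight $2$ for $SL_2(\ZZ)$, so it is zero. Hence $e_2(s)=\Ei_2(\tau+Ls/(2\pi i))$ for $\La_\tau^\mu$. The definitions \eqref{ek} now become Ramanujan's identities, so $e_k(0)=\Ei_k(\tau)$ for $\La^\mu_\tau$. The claim follows by applying the two operations.

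In particular a generically semisimple theory has $\Delta\neq0$. Together with Theorem \ref{degenerate} this proves a). Part c) follows from a) and the bijection above. Part b) follows from c) and Lemma \ref{exist}. \qed

\section{Global mirror symmetry for arbitrary families}\label{sec:6}

\subsection{Proof of Corollary \ref{c1}}
Let $\La$ be the FJRW theory of $(W',G')$, and let $J\in G'$ be the exponential grading element. The central charge is not zero, so some weight of $W'$ is smaller than $\frac12$ and $J^2\neq1$. Choose a character $\chi$ of $G'$ with $\kappa:=\chi(J)^{-2}\neq1$. Let $\psi$ act on the sector of $h\in G'$ by $\chi(h)/\chi(J)$. A class $\La_{g,n}$ vanishes on the sectors $h_1,\dots,h_n$ unless $h_1\cdots h_n=J^{2g-2+n}$ \cite{FJR}. Hence $\psi^*\La_{g,n}=\kappa^{1-g}\La_{g,n}$, and $\La$ is isomorphic to its rescaling by $\kappa$. It follows that $e_2(0)=0$. Since $\kappa^2$ and $\kappa^3$ are not both equal to $1$, we also get $e_4(0)e_6(0)=0$.

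If $\Delta=0$, then all three $e_k(0)$ vanish. In the notation of Theorem \ref{t1} a) we have $e_4(0)=(24b)^2$ and $e_2(0)=-24b-12\nu c$. So $b=\nu c=0$ and $G=0$, contrary to our assumption. Thus $\Delta\neq0$, and $\nu\neq0$ by Theorem \ref{t1} c). Since $e_2(0)=0$, the formulas \eqref{ek} give
$$e_4(0)=288\,\nu\,\langle P,P\rangle_{1,2},\qquad e_6(0)=-864\,\nu^2\langle P,P,P\rangle_{1,3}.$$
Exactly one of these is non-zero, and it can be normalized by rescaling. The remaining statements follow from Theorem \ref{t1}. \qed

\subsection{Proof of Theorem \ref{t2}}
Let $\tau(\si)\in\HH$ be a continuous branch of the modulus along the ray.

Suppose that $j_0=\infty$. In a suitable basis of $H_1$ we have $\operatorname{Im}\tau(\si)\to\infty$. For a constant multiple $A$ of $A_0$, the theory $\La^{\rm SG}(W_\si,A)$ is $\La^\mu_{\tau(\si)}$. So $0$ is a GW point. Conversely, $j(\La^\mu_\tau)=j(\tau)$ tends to $\infty$ as $q\to0$.

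Suppose that $j_0\in\{0,1728\}$. Then $\tau(\si)$ converges to some $\tau_*\in\HH$. By the mirror theorem at $\si=0$ of \cite{MS}, each of the six pairs $(\mu,j_0)$ is realized by an FJRW theory whose Frobenius manifold is Saito's. By Theorem \ref{t1} b) this theory is the Saito--Givental CohFT at $\tau_*$ for some class $A$, and it has $G\neq0$. The Saito--Givental CohFT depends holomorphically on $\tau$ in a flat frame, by the proof of Lemma \ref{exist}. Hence $0$ is an FJRW point.

Conversely, let $\La$ be an FJRW limit with $G\neq0$. It satisfies Definition \ref{def}, so $\Delta\neq0$ by Corollary \ref{c1}. The numbers $e_k(0)$ are continuous under limits, so $j_0=j(\La)\in\{0,1728\}$. By the same corollary $\La$ is determined up to rescaling by $(\mu,j_0)$. A GW limit is determined by $\mu$. The pair $(\mu,j_0)$ can be read off from the theory in both cases. This proves a).

If $j_0$ is finite, the monodromy fixes the limit $\tau_*$ of $\tau(\si)$. If the monodromy is not $\pm1$, then $\tau_*$ is an elliptic point, so $j_0\in\{0,1728\}$.

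Finally, consider a family $W+\si\phi$ as in \cite{MS}. By \cite[Section 2.3]{MS} its singular members are given by $C\si^l=1$, where $C\neq0$ and $l$ is the order of the character by which the diagonal symmetries of $W$ act on $\phi$. These symmetries show that $j$ is a function of $y=C\si^l$. It is not constant, because $\phi$ is non-zero in the Jacobian algebra. The special points lie over $y=0,1,\infty$, and away from these three values $j$ lifts locally to $\HH$. Suppose that the value of $j$ at one of the three were different from $0$, $1728$ and $\infty$. Then $j$ would lift locally there too. We would obtain a non-constant holomorphic map to $\HH$ from the universal cover $\CC$ of a twice punctured sphere, which is impossible. This proves b). \qed

\begin{thebibliography}{BBGL}

\bibitem[Ba]{Ba} Basalaev, A.: \emph{$SL(2,\mathbb{C})$ group action on cohomological field theories.} Lett. Math. Phys. 108 (2018). arXiv:1405.6607.

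\bibitem[BP]{BP} Basalaev, A.; Priddis, N.: \emph{Givental-type reconstruction at a non-semisimple point.} Michigan Math. J. 67 (2018). arXiv:1605.07862.

\bibitem[BBGL]{BBGL} Biswas, I.; Bruzzo, U.; Gra\~na Otero, B.; Lo Giudice, A.: \emph{Yang--Mills--Higgs connections on Calabi--Yau manifolds.} Asian J. Math. 20 (2016).

\bibitem[Bo]{Bo} Boucksom, S.: \emph{On the volume of a line bundle.} Internat. J. Math. 13 (2002), 1043--1063.

\bibitem[CDGP]{CDGP} Candelas, P.; de la Ossa, X.; Green, P.; Parkes, L.: \emph{A pair of Calabi--Yau manifolds as an exactly soluble superconformal theory.} Nuclear Phys. B 359 (1991), 21--74.

\bibitem[CR]{CR} Chiodo, A.; Ruan, Y.: \emph{A global mirror symmetry framework for the Landau--Ginzburg/Calabi--Yau correspondence.} Ann. Inst. Fourier 61 (2011), 2803--2864.

\bibitem[CI]{CI} Coates, T.; Iritani, H.: \emph{On the convergence of Gromov--Witten potentials and Givental's formula.} Michigan Math. J. 64 (2015). arXiv:1203.4193.

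\bibitem[Du]{Du} Dubrovin, B.: \emph{Geometry of 2D topological field theories.} Lecture Notes in Math. 1620, Springer, 1996, 120--348.

\bibitem[DZ]{DZ} Dubrovin, B.; Zhang, Y.: \emph{Bihamiltonian hierarchies in 2D topological field theory at one-loop approximation.} Comm. Math. Phys. 198 (1998), 311--361.

\bibitem[FJR]{FJR} Fan, H.; Jarvis, T.; Ruan, Y.: \emph{The Witten equation, mirror symmetry, and quantum singularity theory.} Ann. of Math. 178 (2013), 1--106.

\bibitem[Fl]{Fl} Flenner, H.: \emph{Restrictions of semistable bundles on projective varieties.} Comment. Math. Helv. 59 (1984), 635--650.

\bibitem[Ge]{Ge} Getzler, E.: \emph{Intersection theory on $\overline{\mathcal{M}}_{1,4}$ and elliptic Gromov--Witten invariants.} J. Amer. Math. Soc. 10 (1997), 973--998.

\bibitem[Gi]{Gi} Givental, A.: \emph{Semisimple Frobenius structures at higher genus.} Internat. Math. Res. Notices 2001, no. 23, 1265--1286.

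\bibitem[GM]{GM} Goresky, M.; MacPherson, R.: \emph{Stratified Morse theory.} Springer, 1988.

\bibitem[GKP]{GKP} Greb, D.; Kebekus, S.; Peternell, T.: \emph{\'Etale fundamental groups of Kawamata log terminal spaces, flat sheaves, and quotients of abelian varieties.} Duke Math. J. 165 (2016). arXiv:1307.5718.

\bibitem[Ha]{Ha} Harvey, R.: \emph{Removable singularities for positive currents.} Amer. J. Math. 96 (1974), 67--78.

\bibitem[HLSW]{HLSW} He, W.; Li, S.; Shen, Y.; Webb, R.: \emph{Landau--Ginzburg mirror symmetry conjecture.} J. Eur. Math. Soc. 24 (2022). arXiv:1503.01757.

\bibitem[He]{He} Hertling, C.: \emph{Frobenius manifolds and moduli spaces for singularities.} Cambridge Tracts in Math. 151, 2002. For (H) see also Theorem 6.3 of arXiv:math/0007187.

\bibitem[Hu]{Hu} Hu, H.: \emph{On exterior powers of reflection representations.} Bull. Aust. Math. Soc. 110 (2024). arXiv:2306.16946.

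\bibitem[JZ]{JZ} Jost, J.; Zuo, K.: \emph{Harmonic maps of infinite energy and rigidity results for representations of fundamental groups of quasiprojective varieties.} J. Differential Geom. 47 (1997), 469--503.

\bibitem[KS]{KS} Krawitz, M.; Shen, Y.: \emph{Landau--Ginzburg/Calabi--Yau correspondence of all genera for elliptic orbifold $\mathbb{P}^1$.} arXiv:1106.6270.

\bibitem[LSZ]{LSZ} Li, J.; Shen, Y.; Zhou, J.: \emph{Higher genus FJRW invariants of a Fermat cubic.} Geom. Topol. 27 (2023).

\bibitem[Lo1]{Lo1} Looijenga, E.: \emph{Root systems and elliptic curves.} Invent. Math. 38 (1976), 17--32.

\bibitem[Lo2]{Lo2} Looijenga, E.: \emph{On the semi-universal deformation of a simple-elliptic hypersurface singularity, II.} Topology 17 (1978), 23--40.

\bibitem[MR]{MR} Milanov, T.; Ruan, Y.: \emph{Gromov--Witten theory of elliptic orbifold $\mathbb{P}^1$ and quasi-modular forms.} arXiv:1106.2321.

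\bibitem[MRS]{MRS} Milanov, T.; Ruan, Y.; Shen, Y.: \emph{Gromov--Witten theory and cycle-valued modular forms.} J. Reine Angew. Math. 735 (2018). arXiv:1206.3879.

\bibitem[MS]{MS} Milanov, T.; Shen, Y.: \emph{Global mirror symmetry for invertible simple elliptic singularities.} Ann. Inst. Fourier 66 (2016), 271--330. arXiv:1210.6862.

\bibitem[Mo]{Mo} Mochizuki, T.: \emph{Asymptotic behaviour of tame harmonic bundles and an application to pure twistor $D$-modules, II.} Mem. Amer. Math. Soc. 185 (2007), no. 870.

\bibitem[MoS]{MoS} Morrison, E.; Strachan, I.: \emph{Polynomial modular Frobenius manifolds.} Physica D 241 (2012). arXiv:1110.4021.

\bibitem[Sa1]{Sa1} Saito, K.: \emph{Period mapping associated to a primitive form.} Publ. RIMS 19 (1983), 1231--1264.

\bibitem[Sa2]{Sa2} Saito, K.: \emph{Extended affine root systems II (flat invariants).} Publ. RIMS 26 (1990), 15--78.

\bibitem[Sat]{Sat} Satake, I.: \emph{Frobenius manifolds for elliptic root systems.} Osaka J. Math. 47 (2010). arXiv:math/0611553.

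\bibitem[ST]{ST} Satake, I.; Takahashi, A.: \emph{Gromov--Witten invariants for mirror orbifolds of simple elliptic singularities.} Ann. Inst. Fourier 61 (2011), 2885--2907.

\bibitem[SZ]{SZ} Shen, Y.; Zhou, J.: \emph{LG/CY correspondence for elliptic orbifold curves via modularity.} J. Differential Geom. 109 (2018). arXiv:1603.02660.

\bibitem[Si]{Si} Simpson, C.: \emph{Higgs bundles and local systems.} Publ. Math. IH\'ES 75 (1992), 5--95.

\bibitem[Te]{Te} Teleman, C.: \emph{The structure of 2D semi-simple field theories.} Invent. Math. 188 (2012), 525--588.

\end{thebibliography}
\end{document}
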